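\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\CP}{{\bf C}P}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Minimal flows on open manifolds]{Minimal flows on euclidean spaces and other open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction.}

Let $X$ be a connected, non-compact manifold. A basic problem is to decide which invariant sets the topology of $X$ imposes on all flows on $X$. The least one can ask for is a non-empty closed invariant set different from $X$. A flow without such a set, that is, one all of whose orbits are dense, is called \emph{minimal}. The question of which manifolds carry minimal flows goes back to Gottschalk \cite{Go}.

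In low dimensions topology does force invariant sets. For flows on the plane this follows from the Poincar\'e--Bendixson theory. For homeomorphisms of a finitely punctured two-sphere it is a theorem of Le Calvez and Yoccoz \cite{LY}, which Franks \cite{Fr} derived from the Conley index. The same index handles orientation reversing homeomorphisms of $\R^3$ \cite{HLR}. In arbitrary dimension, Cornea \cite{Co} proposed to detect bounded orbits on non-compact level hypersurfaces by means of Hopf invariants, as a first step towards periodic orbits of hamiltonian flows. His argument is meant for any flow tangent to the levels.

We show here that, from dimension four on, there are flows with no invariant set to detect.

\begin{theorem}\label{th:main}
Let $n\geq 4$. Each of the following manifolds carries a complete $C^\infty$ flow all of whose orbits are dense:
\begin{itemize}
\item[(i)] the euclidean space $\R^n$;
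\item[(ii)] the complement of a non-empty finite set in a closed, connected $n$-manifold $P$ which has property $(\ast)$ below;
\item[(iii)] the product of any of these with any closed, connected manifold.
\end{itemize}
\end{theorem}

We say that $P$ has property $(\ast)$ if it has a Morse function with one local minimum and one local maximum, whose other critical points have indexes in $[2,n-2]$ and are not joined to one another by flow lines of a suitable gradient-like field. Examples are $S^n$, $\CP^2$, ${\bf H}P^2$ and $S^a\times S^b$ with $a,b\geq 2$. In particular a non-zero Hopf invariant, as in $\CP^2$, does not prevent minimality. The hypersurface of $T^*S^3$ given as an example in \cite{Co} also carries a minimal flow (Corollary \ref{cor:V}).

Deleting a point from a minimal flow on a closed manifold produces a minimal flow on an open one. But $S^{2m}$ and $\CP^2$ have no flow without fixed points, so this remark is of no help for $\R^{2m}$ or for the punctured projective plane. I know of no published example of a minimal flow on a euclidean space of dimension greater than one. The flows constructed here are not hamiltonian, and the problem raised in \cite{Co} of finding analytic conditions that force periodic orbits is not solved here.

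\

Here are the ideas of the proof, together with the plan of the paper.

The closest earlier construction is that of Fathi and Herman \cite{FH}, who used the conjugation method of Anosov and Katok \cite{AK} to obtain minimal flows from torus actions on closed manifolds. That method does not transfer directly to open manifolds (see \cite{Pr}), and $\R^n$ has no free torus action. We write $X$ instead as a closed manifold $M$ with a free action of the two-torus, in which one flow box has been replaced by a non-compact \emph{plug}. Plugs go back to Wilson \cite{Wi}, and plugs that change the topology appear in \cite{Ku}. Unlike these, ours do not have matched ends: the map from entrance to exit is singular, and it cannot be made the identity. The definitions are in Section \ref{sec:def}.

Section \ref{sec:dense} shows that every manifold of this form carries a minimal flow. Changes of the flow made near infinity need not be small for a limit to exist, and we use this freedom in two ways. The first is to compress the plug, so that it takes the place of an arbitrarily thin flow box. The second is to move a prescribed point out of the plug and into the part of $X$ where the torus acts, without changing the map from entrance to exit. The conjugation method can then be applied. Each step also prepares, further out, the region in which the next large changes will be made.

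Section \ref{sec:surg} is Morse theoretical. It builds the plugs needed for Theorem \ref{th:main} out of gradient-like flows without connecting manifolds.

\section{Notation and preliminary definitions.}\label{sec:def}

\subsection{Direction fields and isotopies.}\label{sub:std}

Manifolds and maps are $C^\infty$. A \emph{direction field} is a nowhere vanishing vector field, taken up to multiplication by a positive function. To compare direction fields on $X$ we give them unit length for a fixed complete riemannian metric. Their flows are then complete.

Besides elementary handle theory \cite{Mi} we use three standard facts \cite{Ba}, \cite{Hi}.
\begin{itemize}
\item[(F1)] In a connected manifold without boundary, of dimension at least two, finitely many distinct points can be moved to prescribed distinct points by a compactly supported isotopy. Likewise, finitely many disjoint closed discs, of any dimension, can be moved into prescribed non-empty open sets.
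\item[(F2)] Given an open cover, the end map of a compactly supported isotopy is a finite composition of end maps of isotopies, each compactly supported in one set of the cover.
\item[(F3)] Let $Z'$ be a compact subset of a manifold $\overline X$ and $S$ a closed manifold. Let $Z=Z'\cup (S\times[0,1])$, where $S\times[0,1]$ is smoothly embedded with positive codimension and meets $Z'$ exactly in $S\times\{0\}$. Then $\overline X-Z$ and $\overline X-Z'$ are diffeomorphic.
\end{itemize}
The last fact says, with parameters in $S$, that deleting a properly embedded ray does not change a manifold. We say that $Z$ is obtained from $Z'$ by \emph{attaching a collar}.

\subsection{Torus actions and boxes.}

Let $\T=\R^2/\Z^2$ act freely on a closed, connected $n$-manifold $M$, $n\geq 4$. Fix a compact, connected submanifold with boundary $Q\subset M/\T$ of codimension zero, and a section $\sigma$ of $M\to M/\T$ defined near $Q$. For $\alpha\in\R$ let $Y_\alpha$ be the generator of the flow $y\mapsto (t,\alpha t)\cdot y$. Put
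$$C_\delta=Q\times[-\delta,\delta],\qquad \iota_\alpha(t,q,s)=(t,\alpha t+s)\cdot\sigma(q).$$
The map $\iota_\alpha$ is a local diffeomorphism taking $\partial_t$ to $Y_\alpha$. For a compact interval $J$, we call $(J,\delta)$ \emph{admissible} if $\iota_\alpha$ is injective on $J\times C_\delta$. It is then an embedding on a neighbourhood of this set, and
$$R(J,\delta)=\iota_\alpha(J\times C_\delta)$$
is a flow box. If $\alpha$ is irrational, then for every $J$ the pair $(J,\delta)$ is admissible for all small $\delta$. We write $\lambda_\mu(q,s)=(q,\mu s)$.

\subsection{Plugs and presentations.}

Let $C=C_\delta$ and $J=[a,b]$. Consider an $n$-manifold with corners $W$ carrying a direction field. Suppose that a neighbourhood of $\partial W$ is identified with a neighbourhood of the boundary in $J\times C$, and that the field is $\partial_t$ there. An orbit is \emph{crossing} if it runs from the entrance $\{a\}\times C$ to the exit $\{b\}\times C$. The crossing orbits define a diffeomorphism $\tau:\Omega\to\Omega'$ between open subsets of $C$, the \emph{transit map}. We denote by $\supp\tau$ the complement of the largest open set on which $\tau$ is defined and equals the identity. It is a compact subset of $\Int C$.

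\begin{definition}\label{def:plug}
Such a $W$ is a \emph{plug} if:
\begin{itemize}
\item[(P1)] every orbit meets the entrance or the exit;
\item[(P2)] almost every point of $W$ lies on a crossing orbit;
\item[(P3)] $\Omega$ is connected.
\end{itemize}
\end{definition}

By (P2), $\Omega$ and $\Omega'$ have full measure in $C$. We let $M(W)$ be the manifold obtained by replacing an admissible box of $M$ by $W$, the intervals in the variables $t$ and $s$ being matched by affine maps. All these boxes are isotopic, so $M(W)$ does not depend on $\alpha$, $J$ or $\delta$.

\begin{definition}\label{def:pres}
A \emph{presentation} $(\alpha,J,\delta,e)$ of a direction field $Y$ on $X$ consists of a slope $\alpha$, an admissible pair $(J,\delta)$ and an embedding $e$ into $X$ of a neighbourhood of $M-\Int R(J,\delta)$. We require that $e$ take the direction of $Y_\alpha$ to $Y$ and that
$$\Pi=X-e\big(M-R(J,\delta)\big)$$
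be a plug, with the identification $e\circ\iota_\alpha$ near its boundary.
\end{definition}

The next notion records where $Y$ may be modified. A \emph{cell} is a set $\iota_\alpha(I\times A\times[-\delta,\delta])$, where $A\subset Q$ is compact and $I$ is a non-degenerate compact interval disjoint from $J$. A \emph{sweep} is a finite family of cells whose intervals are pairwise disjoint and for which the interiors of the sets $A$, relative to $Q$, cover $Q$.

\begin{definition}\label{def:round}
A presentation has $m$ \emph{rounds} in $U\subset X$ if there are compact intervals $J=J_0\subset J_1\subset\dots\subset J_m$, with $(J_m,\delta)$ admissible, such that for $1\leq i\leq m$ the set $\Int J_i-J_{i-1}$ contains the intervals of two sweeps, one on each side of $J_{i-1}$, whose cells are mapped into $U$ by $e$. The union of the images of all these cells is the \emph{support} of the rounds.
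\end{definition}

\section{Plugs and dense orbits.}\label{sec:dense}

The purpose of this section is to prove the following result.

\begin{theorem}\label{th:plug}
If $W$ is a non-compact plug, then $X=M(W)$ carries a complete $C^\infty$ flow all of whose orbits are dense.
\end{theorem}

We describe the operations on presentations in \S\ref{sub:moves} and prove two lemmas on the torus action in \S\ref{sub:torus}. They are combined into an inductive step in \S\ref{sub:step}, and the proof ends in \S\ref{sub:limit}.

\subsection{Changing a presentation.}\label{sub:moves}

Fix a presentation $(\alpha,J,\delta,e)$ of $Y$, with plug $\Pi$ and transit map $\tau$.

Let $(J',\delta)$ be admissible, $J\subset J'$, and let $I\subset \Int J'-J$ be a compact interval. Let $\gamma_t$, $t\in I$, be an isotopy of $C_\delta$ from the identity to $\gamma$, compactly supported in $\Int C_\delta$ and stationary near the ends of $I$. To \emph{perform $\gamma$ on $I$} means to replace $Y$ on $e\iota_\alpha(I\times C_\delta)$ by the direction of the curves $t\mapsto e\iota_\alpha(t,\gamma_t(u))$. If the isotopy is supported in $A\times[-\delta,\delta]$, then $Y$ changes only in the image of the corresponding cell.

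Perform finitely many maps on disjoint intervals. Let $g_-$ be the composition of those to the left of $J$, and $g_+$ the composition of those to the right. Then $(\alpha,J',\delta,e)$ is a presentation of the new field, with transit map
\begin{equation}\label{eq:steer}
g_+\circ\tau\circ g_- .
\end{equation}
Indeed, the enlarged plug is $\Pi$ with a flow box added at each end. So (P1) is clear, (P2) follows because $\Omega$ and $\Omega'$ have full measure, and the new domain $g_-^{-1}(\Omega)$ is connected. In particular, $J$ may be enlarged without changing $Y$ or $\tau$.

\begin{lemma}[Narrowing]\label{lem:narrow}
If $\supp\tau\subset\{|s|<\delta'\}$ with $\delta'<\delta$, then $Y$ has a presentation $(\alpha,J,\delta',e')$ with $e'=e$ outside $R(J,\delta)$ and with transit map the restriction of $\tau$. For $u\in C_\delta-C_{\delta'}$, the orbit of $\Pi$ entering at $u$ is $e'\iota_\alpha(J\times\{u\})$.
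\end{lemma}

\begin{proof}
Choose $\delta''<\delta'$ with $\supp\tau\subset\{|s|<\delta''\}$, and let $A=\{(q,s)\in C_\delta:|s|\geq\delta''\}$. The orbits entering in $A$, parametrized proportionally to arc length, give an embedding $\Phi:J\times A\to\Pi$. Since $\tau$ is the identity on $A$, near the points of $J\times A$ that lie on the boundary of $J\times C_\delta$ we have
$$e\iota_\alpha(t,u)=\Phi(\phi(t,u),u),\qquad \partial_t\phi>0 .$$
After shrinking this neighbourhood, extend $\phi$ to a smooth family of increasing diffeomorphisms $\phi(\cdot,u)$ of $J$, $u\in A$, and define $e'$ by the same formula. This is a local diffeomorphism which is injective on the compact set $M-\Int R(J,\delta')$, hence on a neighbourhood of it.

The new plug is a union of orbits of $\Pi$, so it inherits (P1) and (P2). The retraction of $C_\delta$ onto $C_{\delta'}$ along the $s$ direction maps $\Omega$ onto $\Omega\cap C_{\delta'}$, which gives (P3).
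\end{proof}

\begin{lemma}[Compression]\label{lem:compress}
Assume that the presentation has $m\geq 1$ rounds in $U$. Let $S\subset\Int C_\delta$ be compact and let $0<\mu<1$. After a change of $Y$ in the support of the first round, there is a presentation $(\alpha,J_1,\mu\delta,e')$ such that:
\begin{itemize}
\item[(i)] $e'=e$ outside $R(J_1,\delta)$; in particular the other $m-1$ rounds, narrowed to width $\mu\delta$, are still rounds in $U$;
\item[(ii)] the transit map is $\lambda_\mu\tau\lambda_\mu^{-1}$;
\item[(iii)] for $u\in S$, the orbit of the new plug entering at $\lambda_\mu(u)$ contains the orbit of $\Pi$ entering at $u$.
\end{itemize}
\end{lemma}

\begin{proof}
Enlarge $S$ to a compact product $Q'\times[-\delta_0,\delta_0]\subset\Int C_\delta$ containing $\supp\tau$. Let $\eta$ be a multiple of $\partial_s$, compactly supported in $\Int C_\delta$ and equal to $-s\partial_s$ on $S$. Its flow $h$ at time $\log(1/\mu)$ agrees with $\lambda_\mu$ on $S$.

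Given a sweep with sets $A_i$, take a partition of unity $\phi_i$ on $Q$ subordinate to their interiors. The fields $\phi_i\eta$ commute, because the $\phi_i$ do not depend on $s$. Therefore $h$ and $h^{-1}$ are compositions of flows of these fields, and each can be performed in the cells of a single sweep. Perform $h^{-1}$ in the left sweep of the first round and $h$ in the right one.

By \eqref{eq:steer} the transit map becomes $h\tau h^{-1}$. It is supported in $\lambda_\mu(S)\subset\{|s|<\mu\delta\}$. As $\tau$ is injective and equals the identity outside $S$, it maps $S\cap\Omega$ into $S$. Hence $h\tau h^{-1}=\lambda_\mu\tau\lambda_\mu^{-1}$ on $C_{\mu\delta}$. Now apply Lemma \ref{lem:narrow}.
\end{proof}

What matters here is that one round suffices, however small $\mu$ is.

\begin{lemma}[Change of slope]\label{lem:slope}
Assume that the presentation has $m$ rounds. For $\alpha'$ near $\alpha$ there are a diffeomorphism $\chi$ of $M$ preserving each $\T$-orbit, with $\chi\iota_{\alpha'}=\iota_\alpha$ near $J_m\times C_\delta$, and a direction field $Y'$ presented by $(\alpha',J,\delta,e\chi)$. The plug and the support of the rounds are unchanged, and $Y'\to Y$ in $C^\infty$ as $\alpha'\to\alpha$.
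\end{lemma}

\begin{proof}
Choose $f:M\to\R$ with $f\iota_\alpha(t,q,s)=t$ near $J_m\times C_\delta$, and put
$$\chi(y)=\big(0,(\alpha-\alpha')f(y)\big)\cdot y .$$
Then $\chi$ tends to the identity as $\alpha'\to\alpha$. Since $\iota_{\alpha'}(t,q,s)=\iota_\alpha(t,q,s+(\alpha'-\alpha)t)$, we have $\chi\iota_{\alpha'}=\iota_\alpha$ near $J_m\times C_\delta$. So $\chi_*Y_{\alpha'}$ equals $Y_\alpha$ near $R(J_m,\delta)$ and tends to $Y_\alpha$ everywhere. Let $Y'$ be $Y$ on $\Pi$ and the direction of $e_*\chi_*Y_{\alpha'}$ elsewhere.
\end{proof}

\subsection{Two lemmas on the torus action.}\label{sub:torus}

Fix a $\T$-invariant metric on $M$ and the induced metrics on its quotients.

\begin{lemma}\label{lem:place}
Let $\alpha$ be irrational and let $G\subset M$ be an open set meeting every $\T$-orbit over $Q$. There is $\rho>0$ with the following property. For every compact $A\subset Q$ of diameter at most $\rho$ there are intervals $I$, arbitrarily far to the right and arbitrarily far to the left, such that $\iota_\alpha(I\times A\times[-\epsilon,\epsilon])\subset G$ for all small $\epsilon$.
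\end{lemma}

\begin{proof}
For each $q\in Q$ there are a neighbourhood $N_q$ of $q$ and a non-empty open set $O_q\subset\T$ with $O_q\cdot\sigma(N_q)\subset G$. Choose $\rho$ so that every subset of $Q$ of diameter at most $\rho$ lies in some $N_q$. Both halves of the line $t\mapsto(t,\alpha t)$ are dense in $\T$, so they return to $O_q$ at arbitrarily large times.
\end{proof}

The next lemma is a relative form of the basic step of \cite{AK} and \cite{FH}.

\begin{lemma}\label{lem:AK}
Let $\alpha$ be rational and let $G,G'\subset M$ be non-empty open sets. There is a diffeomorphism $k$ of $M$ which preserves $Y_\alpha$, is the identity near the compact set $\Sigma=\iota_\alpha(\R\times Q\times\{0\})$, and is such that $k^{-1}(G)$ and $k^{-1}(G')$ both meet every $\T$-orbit.
\end{lemma}

\begin{proof}
Let $H\subset\T$ be the circle $\{(t,\alpha t)\}$. Then $L=M/H$ is a principal circle bundle over $M/\T$, and $\overline\Sigma=\Sigma/H$ is a section of it over $Q$. The open manifold $L-\overline\Sigma$ is connected, since its projection to $M/\T$ is open and onto, with connected fibres.

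We construct two finite families of discs in $L-\overline\Sigma$, all the discs being pairwise disjoint, such that each family meets every fibre. For small $r$, the closed $r$-balls about a maximal $r$-separated subset of $M/\T$ form a cover, and each ball meets at most $c$ others, with $c$ independent of $r$. Lifting horizontally the radii of a ball gives a disc over it of diameter at most $2r$. The part of $\overline\Sigma$ over the ball has diameter $O(r)$. Choose two such discs over each ball, one disc at a time. The rotations of a new disc that meet $\overline\Sigma$ or an earlier disc form a set of measure $O(r)$. So for small $r$ the choice is always possible.

By (F1), a compactly supported isotopy of $L-\overline\Sigma$ moves the first family into the image of $G$ and the second into the image of $G'$. Lift this isotopy by a connection of the principal $H$-bundle $M\to L$, and let $k$ be the end map of the lift.
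\end{proof}

\subsection{The inductive step.}\label{sub:step}

\begin{proposition}\label{prop:step}
Let $Y$ have a presentation with irrational slope and three rounds, with support $D$. Let $L\subset X-D$ be compact and let $B,B'\subset X$ be non-empty open sets. There is a direction field $Y'$, as $C^\infty$-close to $Y$ on $L$ as desired, such that:
\begin{itemize}
\item[(i)] $Y'$ has a presentation with irrational slope and three rounds, with support $D'\subset B'$;
\item[(ii)] every point of $X-D'$ is joined to $B$ by an arc of orbit of $Y'$ that misses $D'$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose an open set $U\supset D$ whose closure misses $L$. Apart from two applications of Lemma \ref{lem:slope}, all changes of the field will take place in $U$. This gives the approximation on $L$. At the start of each step the current presentation is again denoted by $(\alpha,J,\delta,e)$.

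\emph{Step 1: choice of two points.} Let $\Pi_i=X-e(M-R(J_i,\delta))$ for $0\leq i\leq 3$. These are nested plugs. Choose $x_1\in B$ and $x_2\in B'$ on different orbits and outside the following null sets: the boundaries of the $\Pi_i$, the non-crossing orbits of the $\Pi_i$, and the image under $e$ of $\iota_\alpha(\R\times Q\times\{0\})-R(J,\delta)$.

One of the three sets $\Pi_{i+1}-\Pi_i$ contains neither point. For this $i$, replace $J$ by $J_i$ and keep only the next round. We now have a presentation with one round in $U$, and each $x_l$ is of one of two kinds:
\begin{itemize}
\item[(a)] $x_l$ lies on the crossing orbit of $\Pi$ that enters at a point $u_l\in\Omega\cap\Int C_\delta$;
\item[(b)] $x_l=e(y_l)$, with $y_l\notin R(J_1,\delta)\cup\iota_\alpha(\R\times Q\times\{0\})$.
\end{itemize}

\emph{Step 2: moving the points out of the plug.} Choose $\delta_1<\delta$ with $\supp\tau\subset\{|s|<\delta_1\}$. For the points of kind (a), choose distinct $w_l\in\Int Q\times(\delta_1,\delta)$. By (P3) the manifold $\Omega\cap\Int C_\delta$ is connected. By (F1) there is an isotopy compactly supported in it whose end map $g$ satisfies $g(w_l)=u_l$. Put
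$$g_-=g,\qquad g_+=\tau g^{-1}\tau^{-1}.$$
The second map, extended by the identity, is the end map of an isotopy compactly supported in $\Omega'\cap\Int C_\delta$. We have
\begin{equation}\label{eq:gauge}
g_+\circ\tau\circ g_-=\tau .
\end{equation}

Let $G_0=e^{-1}(U)-R(J_1,\delta)$. This open set meets every $\T$-orbit over $Q$, because it contains the points just beyond the faces $s=\delta$ of the cells of a sweep. Let $\rho$ be given for $G_0$ by Lemma \ref{lem:place}. By (F2), write $g_-$ and $g_+$ as compositions of maps $\gamma$, each the end map of an isotopy compactly supported in the interior of a set $A\times[-\delta,\delta]$ with $A$ of diameter at most $\rho$.

Use Lemma \ref{lem:place} to assign disjoint intervals to these factors, in the order of composition, to the left of $J_1$ for $g_-$ and to the right for $g_+$. Let $J'$ contain $J_1$ and all these intervals in its interior. Further out, choose in the same way the intervals for two more rounds, with $J'\subset J'_1\subset J'_2$. Only now choose $\mu$, so small that:
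\begin{itemize}
\item $(J'_2,\mu\delta)$ is admissible;
\item all the cells just chosen, taken with width $\mu\delta$, lie in $G_0$;
\item $R(J_2',\mu\delta)$ contains none of the points $y_l$.
\end{itemize}

Apply Lemma \ref{lem:compress} with this $\mu$ and with $S$ the set of the $u_l$. This does not change $e$ on $G_0$. Next perform the maps $\lambda_\mu\gamma\lambda_\mu^{-1}$ in their cells, whose images lie in $U$. By \eqref{eq:steer} and \eqref{eq:gauge}, the transit map over $J'$ is still $\lambda_\mu\tau\lambda_\mu^{-1}$, which is supported in $\{|s|<\mu\delta_1\}$. But a point $x_l$ of kind (a) now lies on the orbit entering at $\lambda_\mu(w_l)$, where $s>\mu\delta_1$. Narrow to the width $\mu\delta_1$ by Lemma \ref{lem:narrow}. Then $x_l$ becomes the image of a point of $\iota_\alpha(J'\times\{\lambda_\mu(w_l)\})$, and this point is outside $R(J'_2,\mu\delta_1)$. The points of kind (b) are unaffected.

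We have reached a presentation with two rounds in $U$ for which both open sets
$$G=e^{-1}(B)-R(J_2,\delta),\qquad G'=e^{-1}(B')-R(J_2,\delta)$$
are non-empty.

\emph{Step 3: conjugation.} Make the slope rational by Lemma \ref{lem:slope}. The sets $G,G'$, defined for the new presentation, are still non-empty. Let $k$ be given by Lemma \ref{lem:AK}, and choose $\mu$ so small that $k$ is the identity near $R(J_2,\mu\delta)$. Apply Lemma \ref{lem:compress}, using the first round, to obtain $e'$. Since $k$ preserves $Y_\alpha$, the data $(\alpha,J_1,\mu\delta,e'k)$ present the same field, and one round in $U$ remains. The sets $k^{-1}(G)$ and $k^{-1}(G')$ meet every $\T$-orbit, miss $R(J_2,\mu\delta)$, and are mapped by $e'k$ into $B$ and $B'$. Finally make the slope irrational again by Lemma \ref{lem:slope}.

We now have a presentation with irrational slope and one round in $U$, and open sets $G,G'\subset M-R(J_1,\delta)$, each meeting every $\T$-orbit, such that $e(G)\subset B$ and $e(G')\subset B'$.

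\emph{Step 4: the new rounds.} Every half-orbit of $Y_\alpha$ is dense in a $\T$-orbit, and so meets $G$. By compactness there is $\ell$ such that every orbit segment of duration $\ell$ meets $G$. By Lemma \ref{lem:place} applied to $G'$, choose the intervals of three rounds beyond $J_1$, at distances greater than $2\ell$ from one another and from $J_1$. Let $J^*$ be a compact interval containing the $2\ell$-neighbourhood of $J_1$ and of all these intervals. Choose $\mu$ so small that $(J^*,\mu\delta)$ is admissible and the new cells, of width $\mu\delta$, lie in $G'$. Apply Lemma \ref{lem:compress} with the remaining old round, and call the resulting field $Y'$. The embedding is unchanged on $G$ and $G'$, so (i) holds.

To prove (ii), let $E\subset M$ be the union of $R(J_1,\mu\delta)$ and the new cells, and let $y\in M-E$. Suppose that the forward and the backward orbit segments of duration $\ell$ from $y$ both meet $E$. Then $y=\iota_\alpha(t,u)$ lies between points $\iota_\alpha(t_1,u)$ and $\iota_\alpha(t_2,u)$ of $E$, with $t_1,t_2\in J^*$, $u\in C_{\mu\delta}$ and $t_2-t_1\leq 2\ell$. By admissibility and the spacing of the intervals, these two points lie in the same cell or both in the box. Hence $y\in E$, a contradiction. So one of the two segments misses $E$. It meets $G$, and its image is an arc of orbit of $Y'$ that meets $B$ and misses $D'$.

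This proves (ii) for points outside the plug. The plug is disjoint from $D'$, and by (P1) each of its points is joined inside it to the entrance or the exit. Continuing slightly further we reach the image of a point of $M-E$, to which the previous case applies.
\end{proof}

\subsection{Passing to the limit.}\label{sub:limit}

We now prove Theorem \ref{th:plug}. Construct $X=M(W)$ with an irrational slope, with $J=[0,1]$, and with $\delta$ so small that $([-4,5],\delta)$ is admissible. The resulting field $Y_0$ has a presentation with three rounds, each sweep being a single cell with $A=Q$. Let $D_0$ be their support and put $L_0=\emptyset$. Let $B_1,B_2,\dots$ be a basis of non-empty open sets of $X$, and let $K_1\subset K_2\subset\dots$ be compact sets whose interiors cover $X$.

Suppose that $Y_{j-1}$, the support $D_{j-1}$ of its rounds, a compact set $L_{j-1}\subset X-D_{j-1}$ and positive numbers $\epsilon_1,\dots,\epsilon_{j-1}$ have been constructed. Apply Proposition \ref{prop:step} with $L=L_{j-1}$, $B=B_j$ and $B'=X-(L_{j-1}\cup K_j)$. The last set is not empty because $X$ is not compact. We obtain $Y_j$ and $D_j$, with
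$$\|Y_j-Y_{j-1}\|_{C^j(L_{j-1})}<2^{-j}\min\{1,\epsilon_1,\dots,\epsilon_{j-1}\}.$$
Each point of $K_j$ is joined to $B_j$ by an arc of orbit that misses the compact set $D_j$. By continuity of the flow and compactness of $K_j$, these arcs can be taken of bounded length and inside a compact subset of $X-D_j$. Choose a compact neighbourhood $L_j\subset X-D_j$ of this subset which contains $L_{j-1}\cup K_j$. By continuous dependence on the vector field, there is $\epsilon_j>0$ with the following property: for every smooth field that is $\epsilon_j$-close to $Y_j$ on $L_j$, every orbit through $K_j$ meets $B_j$.

The unit fields $Y_j$ converge, with all derivatives and uniformly on compact sets, to a smooth unit field $Y$, whose flow is complete. For each $j$, the field $Y$ is $\epsilon_j$-close to $Y_j$ on $L_j$. A given point belongs to $K_j$ for all large $j$, and a given non-empty open set contains $B_j$ for infinitely many $j$. So every orbit of $Y$ is dense. \qed

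\section{Surgery and the construction of plugs.}\label{sec:surg}

It remains to write the manifolds of Theorem \ref{th:main} in the form $M(W)$. We first use compact plugs with zeros to turn $M$ into a sphere. We then delete a contractible set that contains all the zeros.

\subsection{Plugs from gradient-like fields.}\label{sub:delete}

Let $\overline W$ be a compact manifold with a vector field, standard near the boundary as in Definition \ref{def:plug}. Call it a \emph{singular plug} if the following conditions hold:
\begin{itemize}
\item the zeros are finitely many non-degenerate saddles and normally hyperbolic circles of saddles;
\item every half-orbit that does not reach the boundary converges to a zero;
\item no non-constant orbit converges to zeros in both directions;
\item the set $A\subset C$ of entrance points of non-crossing orbits is a finite union of closed submanifolds of codimension at least two.
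\end{itemize}

Let $\Gamma\subset\Int C$ be a finite union of compact submanifolds, possibly with boundary, of codimension at least two. Place it at a level $t_0>a$ of the entrance collar. Let $Z(\Gamma)$ be the union of $\{t_0\}\times\Gamma$, of the forward orbits of $\{t_0\}\times(\Gamma\cap A)$, and of all the zeros. This is a compact subset of the interior of $\overline W$.

\begin{lemma}\label{lem:delete}
$\overline W-Z(\Gamma)$ is a plug.
\end{lemma}

\begin{proof}
An orbit of $\overline W$ that misses $Z(\Gamma)$ reaches the entrance or the exit. Any other non-constant orbit passes once through $\{t_0\}\times\Gamma$. Its part before that point reaches the entrance. Its part after that point is either deleted or reaches the exit. This proves (P1). The non-crossing orbits lie in the stable and unstable manifolds of the zeros or in the flow lines through $\{t_0\}\times\Gamma$, which gives (P2). Finally, $\Omega=C-(A\cup\Gamma)$ is connected for reasons of codimension.
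\end{proof}

We use two kinds of singular plugs. Each is defined over a subdomain of $C$ and is extended by the product field over the rest.

\subsubsection{Surgery on a circle.}

Let $d\geq 4$. Take the trace of the surgery on the circle $\gamma=S^1\times\{0\}$ in $S^1\times D^{d-2}$, followed by its mirror image. The resulting $d$-manifold $W_d$ is the flow box over $S^1\times D^{d-2}$, surgered along a copy of $\gamma$. It has a gradient-like field with two zeros, linear in Morse charts, whose stable manifolds have dimensions $2$ and $d-2$.

In the middle level, the unstable sphere of the first zero and the stable sphere of the second both equal the belt sphere $\{0\}\times S^{d-3}\subset D^2\times S^{d-3}$. Change the field by an isotopy of this level, so that the second sphere becomes $\{z\}\times S^{d-3}$ for a small $z>0$. Then no orbit joins the two zeros. Following the second sphere back to the entrance, we find
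$$A=\gamma\cup\gamma',\qquad \gamma'=\{1\}\times S^{d-3}_\epsilon ,$$
where $S^{d-3}_\epsilon\subset D^{d-2}$ is a small sphere about the origin. Since $d\geq 4$, both $\gamma$ and $\gamma'$ have codimension at least two. So $W_d$ is a singular plug.

\subsubsection{Connected sum.}\label{sub:sum}

Let $P$ have property $(\ast)$. Remove from $P$ small discs about the minimum and the maximum, and a thin flow tube about an orbit that joins them. The removed set is a ball. The holonomy of the tube extends to a diffeomorphism between the boundary spheres of the two discs. Therefore what remains is a singular plug $W_P$ over $D^{n-1}$. A zero of index $i$ contributes to $A$ a sphere of dimension $i-1\leq n-3$.

\subsection{Euclidean spaces.}\label{sub:eucl}

We prove Theorem \ref{th:main} (i). Below, $v$ denotes a unit vector.

\subsubsection{Even dimensions.}

Let $M=S^1\times S^{n-1}$. The torus acts freely, by rotation on the first factor and by the Hopf action on the second, with quotient $\CP^{n/2-1}$. Embed $Q=S^1\times D^{n-3}$ in an affine chart, and let $\sigma_0$ be a section of the Hopf bundle over this chart. Put $\sigma(x,y)=(x,\sigma_0(x,y))$.

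Insert $W_n$ along the core circle of the box. This circle meets each sphere $\{x\}\times S^{n-1}$ once, transversally. So the $2$-handle attached along it cancels the $1$-handle of $S^1\times D^n$, and the surgered manifold is $S^n$.

Let $\Gamma=\{1\}\times[0,\epsilon]v$, a segment from $\gamma$ to $\gamma'$. Then $Z(\Gamma)$ is an arc joining the two zeros, made of three smooth pieces. By (F3), $S^n-Z(\Gamma)$ is diffeomorphic to $\R^n$. Lemma \ref{lem:delete} and Theorem \ref{th:plug} apply.

\subsubsection{Odd dimensions.}\label{sub:odd}

Now $n\geq 5$. Let $M=\T\times S^{n-2}$, with the action on the first factor. Embed $Q=\T\times D^{n-4}$ in $S^{n-2}$ and put $\sigma(x,y)=(x,(x,y))$. The cross-section $C$ contains a neighbourhood $S^1\times(S^1\times D^{n-3})$ of its core torus. Insert $S^1\times W_{n-1}$ over this neighbourhood.

Choose $u_0=(1,rv)\in S^1\times D^{n-3}$ with $r$ close to $1$, so that $W_{n-1}$ is a product over a small $(n-2)$-disc $\Delta$ centered at $u_0$. Insert $W_n$ over $S^1\times\Delta$, along the circle $\kappa=S^1\times\{u_0\}$. The two insertions involve different orbits, so together they form a singular plug. It has two circles of zeros and two isolated zeros, and
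$$A=(S^1\times\gamma)\cup(S^1\times\gamma')\cup\kappa\cup\kappa',$$
where $\kappa'$ is a small sphere about $u_0$ in $\{1\}\times\Delta$.

The surgered manifold is again $S^n$. To see this, view $M$ as the boundary of $\T\times D^{n-1}$. The box is a tubular neighbourhood of a section of $M\to\T$, so after an isotopy its parametrization preserves the fibres over $\T$. The first insertion then amounts to attaching a cancelling $2$-handle to each fibre $S^1\times D^{n-1}$ of the projection to the first circle. This produces a $D^n$-bundle over $S^1$, that is, a ball with one $1$-handle. The circle $\kappa$ is a section of its boundary, so the $2$-handle attached along $\kappa$ cancels this $1$-handle and leaves a ball.

Let $\Gamma$ be the annulus $S^1\times\{1\}\times[0,r]v$. Its codimension in $C$ is $n-3\geq2$. It meets $S^1\times\gamma$ and $S^1\times\gamma'$ in one circle each, has $\kappa$ as a boundary component, and meets $\kappa'$ in one point. The forward orbits of $\kappa$, with their limit, form a smooth $2$-disc. The set $Z(\Gamma)$ is obtained from this disc by successively attaching collars: first $\Gamma$, then two annuli ending at the circles of zeros, and finally an arc ending at the last zero. The complement of a smooth disc in $S^n$ is $\R^n$. By (F3) the same is true of the complement of $Z(\Gamma)$, and we conclude as before. \qed

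\subsection{Further applications and examples.}

\subsubsection{End of the proof of Theorem \ref{th:main}.}

For (ii), start from the construction of \S\ref{sub:eucl}. Insert in addition $W_P$ over a small disc of $C$ that is disjoint from $\Gamma$ and over which the singular plug is a product. The closed manifold $\overline X$ obtained in this way is $P$ with a ball removed and a ball glued back. So $\overline X$ and $P$ become diffeomorphic after deleting any positive number $r$ of points from each.

For each zero of $W_P$, add to $\Gamma$ an arc from a point of $\Gamma-A$ to the corresponding sphere of $A$. Since $\dim C\geq3$ and all the sets involved have codimension at least two, these arcs can be taken pairwise disjoint, with interiors missing $A$ and the old $\Gamma$. Each of them adds two collars to $Z(\Gamma)$: the arc itself and the forward orbit of its end point. Add also $r-1$ isolated points outside $A$. By (F3), $\overline X-Z(\Gamma)$ is $\overline X$ minus $r$ points. Lemma \ref{lem:delete} and Theorem \ref{th:plug} give (ii).

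For (iii), let $N$ be closed and connected. Replace $M$, $Q$, $W$ by $N\times M$, $N\times Q$, $N\times W$, with $\T$ acting trivially on $N$. Conditions (P1)--(P3) are preserved, and Theorem \ref{th:plug} applies to $N\times M(W)$. \qed

\subsubsection{A level hypersurface.}

In \cite[\S3.3]{Co} one finds the hypersurface
$$V=\{x_1+y_1^2+y_2^2-y_3^2=1/2\}\subset S^3\times\R^3\approx T^*S^3 ,$$
where $x_1$ is the height function of $S^3$. It separates two critical points whose connecting manifold has a non-zero bordism class.

\begin{corollary}\label{cor:V}
$V$ carries a complete smooth flow all of whose orbits are dense.
\end{corollary}

\begin{proof}
Forgetting $y_3$ identifies each half $V\cap\{\pm y_3\geq 0\}$ with the complement in $S^3\times\R^2$ of the ball $\{x_1+y_1^2+y_2^2<1/2\}$. So $V$ is the connected sum of two copies of $S^3\times\R^2=S^5-S^1$. All links of two circles in $S^5$ are isotopic, so $V$ is the complement of any such link.

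Use the singular plug of \S\ref{sub:odd} with $n=5$. Let $\Gamma$ consist of two disjoint arcs with interiors missing $A$, one from $S^1\times\gamma$ to $\kappa$ and the other from $S^1\times\gamma'$ to $\kappa'$. Then $Z(\Gamma)$ consists of the two circles of zeros, each with an arc attached. By (F3) its complement is $V$.
\end{proof}

\begin{remark}
The argument for bounded orbits in \cite[\S3.2]{Co} uses, in their absence, a regular index pair $(L_1,L_0)$ for the empty set such that $L_1-L_0$ contains a prescribed compact set. On an open manifold such a pair need not exist. On the punctured $\CP^2$, for instance, it would let us deform a projective line into $L_0$, and so off itself. Its existence must therefore be regarded as a hypothesis on the flow at infinity. The gradient of a function without critical points already shows this much. Theorem \ref{th:main} and Corollary \ref{cor:V} show that without such a hypothesis there may be no proper closed invariant set of any kind.
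\end{remark}

\subsubsection{Final comments and questions.}

\

A. Does every connected open manifold of dimension at least four carry a minimal flow? Condition (P1) limits our method, because every orbit that joins two zeros of a singular plug has to be deleted. By \cite[Theorem 1]{Co}, relative Hopf invariants obstruct the removal of such orbits by a change of gradient.

B. The proof does not reach dimension three. There the transit map of a surgery is singular along curves in a surface, and the general position arguments behind (P1) and (P3) fail.

C. Compression does not preserve volume, and still less a symplectic form. Is there a minimal Reeb flow on $\R^{2m+1}$ for some $m\geq 2$? Is there a hamiltonian on the standard $\R^{2m}$, $m\geq 2$, whose flow is minimal on every level?

\end{document}
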